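# Irregular connections and $p$-adic Galois representations of large conductor.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a $p$-adic field. We attach a $(\varphi,\Gamma)$-module over $L$ to a character of a torus together with differential systems $t\frac{d}{dt}+\Lambda t+\Theta$, one for each embedding of $L$. This gives explicit coordinates on an open subset of the moduli of $p$-adic Galois representations of any rank. The subset contains the de Rham representations of a given generic type of large conductor, in all weights, and these are the systems with trivial monodromy. As an application, near a newform which is sufficiently ramified and not potentially split at $p$, the three-dimensional deformation space is a polydisc whose modular points are exactly the integral points of a cone.

## 1. Introduction.

In [AI], F. Andreatta and A. Iovita construct $p$-adic $L$-functions over an imaginary quadratic field at a prime $p$ which does not split. They let the infinity type of a Hecke character move $p$-adically, provided its conductor at $p$ is large. From the Galois side this is surprising. The induced two-dimensional representations are in general supercuspidal at $p$ and their Frobenius slopes grow with the weight, so the theories of Hida and Coleman do not explain why they should vary well.

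We show that the phenomenon does not depend on complex multiplication, and that much more than the weight can move. When the conductor is large, a whole open subset of the space of local Galois representations, most of whose points are neither de Rham nor trianguline, is described by algebraic differential equations with one irregular singularity.

*The local correspondence.*

Let $L/\mathbb Q_p$ have degree $d$, let $\mathcal K$ be an étale $L$-algebra of degree $n\ge2$, and let $\psi$ be a finite order character of $\mathcal O_{\mathcal K}^\times$. Over a splitting field it gives $n$ characters $\psi_i$. We call $\psi$ *generic* if the conductors of the $\psi_i/\psi_j$, $i\ne j$, are large and close to one another (Definition 3.2). A de Rham representation has *type* $\psi$ if its Weil–Deligne representation is induced from a smooth character of $\mathcal K^\times$ extending $\psi$. This includes principal series types, when $\mathcal K=L^n$, and supercuspidal types, when $\mathcal K$ is a field.

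To $\psi$ and each embedding $\sigma$ of $L$ we attach a diagonal matrix $\Lambda_\sigma$ with distinct entries. Let $\mathcal S$ be the smooth rigid space of pairs $(\delta,\Theta)$ of the following kind: $\delta$ is a character of $\mathcal K^\times$ near $\psi$, and $\Theta=(\Theta_\sigma)$ is a tuple of bounded $n\times n$ matrices whose diagonal entries are the weights of $\delta$ (see §3.3 and §4.1). Put
$$\nabla_\sigma=t\frac{d}{dt}+\Lambda_\sigma t+\Theta_\sigma ,$$
and let $F_\sigma=1+O(1/t)$ be the formal gauge transformation which diagonalizes $\nabla_\sigma$ at infinity.

**Theorem 1.1.** *Let $\psi$ be generic. There is an analytic family $D(\delta,\Theta)$ of $(\varphi,\Gamma)$-modules of rank $n$ for $L$, parametrized by $\mathcal S$, with the following properties.*

*a) Fontaine's connection on $D(\delta,\Theta)$ at $\sigma$ is $\nabla_\sigma$. In particular its Sen operator is $\Theta_\sigma$.*

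*b) The morphisms $D(\delta,\Theta)\to D(\delta',\Theta')$ are the monomial maps $f$ from $\delta$ to $\delta'$ (§4.3) for which all the $F'_\sigma f_\sigma F_\sigma^{-1}$ are polynomial in $t$.*

*c) The family is versal at every point. Every family of Galois representations passing through one of its members is, near that point, a pull-back of it.*

*d) $D(\delta,\Theta)$ is de Rham if and only if every $\nabla_\sigma$ has a full set of Laurent series solutions at $t=0$. Every de Rham representation of type $\psi$, with any Hodge–Tate weights, belongs to the family.*

*Modular points.*

Let $p$ be odd and let $f$ be a newform of weight $k\geq2$. Let $\Sigma$ be a finite set of primes containing $p$ and the primes dividing the level. Normalize $\rho_f$ to have Hodge–Tate weights $0$ and $k-1$. It defines a point of the rigid space $\mathfrak X$ of two-dimensional pseudo-characters of $G_{\mathbb Q,\Sigma}$.

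**Theorem 1.2.** *There is an integer $n_0$, depending only on $p$, with the following property. Suppose that $p^{n_0}$ divides the level of every twist of $f$, and that $\rho_f$ is not a sum of two characters on any open subgroup of $G_{\mathbb Q_p}$. Then there are an integer $M$, a neighbourhood $\mathcal U$ of $\rho_f$ in $\mathfrak X$, and an isomorphism $(h_1,h_2,s)$ from $\mathcal U$ onto the closed polydisc of radius $p^{-M}$ about $(0,k-1,k-1)$, where $h_1,h_2$ are the Sen weights, such that the following are equivalent for $u\in\mathcal U$:*

*i) $\rho_u$ is a Tate twist of the representation attached to a newform;*

*ii) $\rho_u$ is de Rham at $p$;*

*iii) at $u$, the numbers $h_1,h_2,s$ are integers and $\min(h_1,h_2)<s\le\max(h_1,h_2)$.*

Thus $f$ lies in an analytic family of classical newforms $f_{k',m}$ with *two* integer parameters $0\le m\le k'-2$. This family contains every newform of weight at least $2$, unramified outside $\Sigma$, which is sufficiently congruent to $f$ (Corollary 6.1). The result applies equally when $f$ is supercuspidal at $p$.

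*The method.*

On a small disc about the point $\infty$ of the Fargues–Fontaine curve, Fontaine's period $t$ is a coordinate. There a character of large conductor becomes isomorphic to an exponential $e^{\lambda t}$ with $|\lambda|$ large. The series $F_\sigma$, which in general diverges over $\mathbb C$, converges $p$-adically near the boundary of this disc. We use it to glue $\nabla_\sigma$ on the disc to a sum of characters outside.

The idea that $p$-adic powers of a connection converge when the conductor is large is taken from [AI]; in the cyclotomic variable it appears in the work of Rodrigues Jacinto [RJ]. Remark 5.4 shows that $F_\sigma$ is a non-abelian version of such a power. Lemma 3.1 is a form of Dwork's splitting of a character by an exponential. The systems $\nabla_\sigma$ are Birkhoff's normal forms, and the isomorphisms in b) are Schlesinger transformations [JM]. The $p$-adic convergence of formal solutions goes back to Clark and Baldassarri [Ba].

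The moduli stack of $(\varphi,\Gamma)$-modules is studied in [EGH] and shown to be an Artin stack in [Mi]. Filtered modules and triangulations describe loci of positive codimension in it, while Theorem 1.1 describes an open part. Gouvêa and Mazur [GM] used the infinite fern to prove Zariski density of modular points; Theorem 1.2 locates these points exactly in $\mathcal U$. For principal series of large conductor, slopes are studied in [LWX] and crystabelline deformation rings in [An].

Conti [Con] proves, under residual hypotheses, that supercuspidal families have complex multiplication. His definition of a family requires a Frobenius eigenvalue to vary analytically, which does not happen in ours.

We have not computed the lower bound on the conductor, and the method says nothing about tamely ramified types.

## 2. Preliminaries on the Fargues–Fontaine curve.

Our $p$-adic base fields lie in $\overline{\mathbb Q}_p$, whose completion is $C$, and $|p|=1/p$. The coefficient field $E$ is a finite extension of $\mathbb Q_p$, enlarged whenever necessary. The cyclotomic character $\chi$ has weight $1$.

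### 2.1. Equivariant bundles.

Let $X=Y/\varphi^{\mathbb Z}$ be the adic Fargues–Fontaine curve of $C^\flat$. Let $\infty$ be its point with completed local ring $B_{\rm dR}^+$. For an affinoid $E$-algebra $A$, a *$G_L$-bundle over $A$* is a vector bundle on $X_A=X\times{\rm Spa}\,A$ with a continuous semilinear action of $G_L$. A *modification* is an equivariant isomorphism away from $\infty$ which is meromorphic at $\infty$. We use the following known facts.

**(B1)** $G_L$-bundles over $A$ are equivalent to $(\varphi,\Gamma)$-modules over the Robba ring of $L$ with coefficients in $A$. Galois representations embed fully faithfully by $V\mapsto V\otimes\mathcal O$. See [EGH, §5.1].

**(B2)** A continuous character $\delta\colon L^\times\to A^\times$ defines a line bundle $\mathcal O(\delta)$, which determines $\delta$. The construction is multiplicative, and restriction to a finite extension corresponds to composition with the norm. The pull-back of $\mathcal O(\delta)$ to $Y$ is the trivial bundle twisted by $\delta\circ\chi_\pi$, where $\chi_\pi$ is a Lubin–Tate character. An *algebraic* character $\kappa^m(u)=\prod_\sigma\sigma(u)^{m_\sigma}$ gives the modification of $\mathcal O$ generated by $t^{m_\sigma}$ on the $\sigma$-part of $\infty$. Over $E$, the equivariant maps $\mathcal O(\delta)\to\mathcal O(\delta')$ with a pole allowed at $\infty$ form a line if $\delta/\delta'$ is algebraic, and vanish otherwise. See [KPX, §6.2].

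**(B3)** For bundles over $E$ one has, by [Li],
$$\dim{\rm Ext}^1(D,D')=[L:\mathbb Q_p]\,{\rm rk}D\,{\rm rk}D'+\dim{\rm Hom}(D,D')+\dim{\rm Hom}(D',D(1)).$$

**(B4)** If the fibre of a $G_L$-bundle at a rigid point is a Galois representation, then the bundle is a family of Galois representations on a neighbourhood of that point [KL, Thm. 0.2].

**(B5)** A bundle over $E$ is de Rham if its completed stalk at $\infty$, with $t$ inverted, is generated by the invariants of an open subgroup of $G_L$. The stalk is then ${\rm Fil}^0(B_{\rm dR}\otimes D_{\rm dR})$. Modifications preserve potential crystallinity and the Weil–Deligne representation. Two potentially crystalline bundles with the same Weil–Deligne representation are modifications of each other. For smooth $\delta$, the bundle $\mathcal O(\delta)$ is potentially crystalline with Weil–Deligne representation $\delta$. See [Be] and [FF, Ch. 10].

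### 2.2. Discs around $\infty$.

Let $\xi=p-[p^\flat]$, a generator of the kernel of $\theta\colon A_{\inf}\to\mathcal O_C$. For $a\ge2$, let $B_a^+$ be the $p$-adic completion of $A_{\inf}[z]/(p^az-\xi)$, and put $B_a=B_a^+[1/p]$.

Then $B_a$ is the ring of functions on $U_a=\{|\xi|\le|p^a|\}\subset Y$. This set maps isomorphically onto a Galois stable open subset of $X$. The ring $B_a^+$ is $p$-torsion free, and
$$B_a^+/p=(\mathcal O_C/p)[z],\qquad B_a^+/z=\mathcal O_C .$$
Put $B^\dagger=\bigcup_aB_a$.

**Lemma 2.1.** *a) The map $B_a\to B_{\rm dR}^+$ is injective.*

*b) If $f\in B^\dagger$ and $\theta(f)\in p^m\mathcal O_C$, then $f\in p^mB_a^+$ for all large $a$. If $\theta(f)\neq0$, then $f$ is a unit of $B^\dagger$.*

*c) $B^\dagger$ contains $\overline{\mathbb Q}_p$ and $B_{\rm cris}^+$.*

*Proof.* a) An element of $B_a^+$ in the kernel is divisible in $B_a^+$ by every power of $z$. Hence it vanishes modulo $p$. Dividing by $p$ and repeating shows that it is zero.

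b) Subtracting an element of $p^mA_{\inf}$, we may assume $f=\xi h$ with $h\in B^\dagger$. Since $\xi\in p^aB_a^+$, the first claim follows. If $\theta(f)\ne0$, the product of $f$ with a lift of $\theta(f)^{-1}$ lies in $1+pB_a^+$ for large $a$.

c) By b), Newton's iteration for the minimal polynomial of an algebraic number, started at any lift of that number, converges in $B_a$ for large $a$. Finally $\xi^k/k!\in B_a^+$ for all $k$. ∎

Choose $\omega_0\in\overline{\mathbb Q}_p$ with $|\omega_0|=|\theta(t/\xi)|$, and put $r_a=|p^a\omega_0|$. Let $K'$ be a finite extension of $\mathbb Q_p(\omega_0)$. For large $a$ we have
$$\mathcal O_{K'}\subset B_a^+,\qquad t/(\omega_0\xi)\in(B_a^+)^\times. \tag{1}$$
Then $U_a$ is the disc $|t|\le r_a$ around $\infty$.

**Lemma 2.2.** *Assume (1). If the image of $f\in B_a$ in $B^+_{\rm dR}$ is $\sum f_mt^m\in K'[[t]]$, then this series converges for $|t|<r_a$ and equals $f$ on $U_{a+1}$.*

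*Proof.* We may assume $f\in B_a^+$. Then $f_0\in\mathcal O_{K'}$, and $f-f_0$ is divisible in $B_a^+$ by $t/(p^a\omega_0)$. By induction $|f_m|r_a^m\le1$. The equality follows from Lemma 2.1 a). ∎

**Lemma 2.3.** *Suppose $\mu_{p^2}\subset K'$. Let $\mathcal M$ be a finite free $K'[[t]]$-module with a connection $\nabla$ above $t\frac d{dt}$. Assume that $g\mapsto\exp(\log\chi(g)\nabla)$ defines an action of $G_{K'}$ on every $\mathcal M/t^N$. Then*
$$(B_{\rm dR}^+\otimes_{K'[[t]]}\mathcal M)^{G_{K'}}=\mathcal M^{\nabla=0}.$$

*Proof.* Work modulo $t^N$ and put $K'_\infty=K'(\mu_{p^\infty})$. The coordinates of an invariant vector $v$ are fixed by $G_{K'_\infty}$, and they lie in a finite dimensional Galois stable $K'$-space. By the theorem of Sen and Fontaine [Fo, §3], they lie in $K'_\infty[t]/t^N$. So they are fixed by an open subgroup, which gives $\nabla v=0$. Thus $G_{K'}$ acts on $v$ only through its coefficients in $K'_\infty$, and these must lie in $K'$. The converse is clear. ∎

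## 3. Characters of large conductor.

Fix a finite Galois extension $K/\mathbb Q_p$ with uniformizer $\pi$, and an integer $b\ge0$. Put $\nu=b+7$. The conductor of a character of $\mathcal O_K^\times$ means its exponent in $\pi$.

### 3.1. Lubin–Tate periods.

Let $\mathfrak G$ be the Lubin–Tate group of a Lubin–Tate polynomial $[\pi]$. Let $\chi_\pi\colon G_K\to\mathcal O_K^\times$ be its character, and let $(\varpi_m)$ generate its Tate module, with $\varpi_0=0$.

By [Col, §§8–9], there are elements $y_m$ of $A_{\inf,K}=A_{\inf}\otimes_{W(k_K)}\mathcal O_K$ with
$$\theta(y_m)=\varpi_m,\qquad[\pi]y_{m+1}=y_m,\qquad g(y_m)=[\chi_\pi(g)]y_m .$$
The element $t_\pi=\log_{\mathfrak G}(y_0)$ is a uniformizer of $B_{\rm dR}^+$, and $g(t_\pi)=\chi_\pi(g)t_\pi$. Put $w_{\rm id}=t_\pi/t$.

For $\tau\ne{\rm id}$ in ${\rm Gal}(K/\mathbb Q_p)$, the crystalline character $\tau\chi_\pi$ has a period $w_\tau$ which is a unit of $B^+_{\rm dR}$. Thus $g(w_\tau)=\tau\chi_\pi(g)w_\tau$. By Lemma 2.1, all the $w_\tau$ are units of $B^\dagger$.

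Fix a finite Galois extension $K'/\mathbb Q_p$ containing $K$, $\omega_0$, $\mu_{p^\nu}$, $\mathfrak G[p^2]$, and elements $\omega_\tau$ with $|\theta(w_\tau)/\omega_\tau-1|\le|p^\nu|$. The kernel of $\theta$ on $A_{\inf,K}$ is principal. So Lemma 2.1 gives $a_0$ such that for $a\geq a_0$ condition (1) holds and
$$w_\tau/\omega_\tau\in1+p^\nu B_a^+,\qquad\ker(\theta|A_{\inf,K})\subset p^2B_a^+ . \tag{2}$$
In particular every $y_m$ is topologically nilpotent in $B_a^+$. Both $K'$ and $a_0$ depend only on $K$ and $b$.

### 3.2. Characters and exponentials.

**Lemma 3.1.** *There is a constant $c_0=c_0(K,b)$ such that for each $c\ge c_0$ there are $a\ge a_0$ and a real number $\Delta$, with $p^4\le\Delta r_a<p^5$, having the following property.*

*Let $\eta_1,\dots,\eta_n\colon\mathcal O_K^\times\to E^\times$ have conductors at most $c$, and suppose the ratio of any two has conductor at least $c-b$. Let $\sigma\colon\overline{\mathbb Q}_p\to\overline E$ be an isomorphism over $\mathbb Q_p$. After enlarging $E$, there are $\lambda_i\in E$ and units $u_i\in B_a\otimes_{K',\sigma}E$ such that*
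$$|\lambda_i|\le p^b\Delta,\qquad|\lambda_i-\lambda_{i'}|\ge\Delta\quad(i\ne i'),$$
$$\eta_i(\chi_\pi(g))\,g(u_i)=\exp\big((\chi(g)-1)\lambda_it\big)\,u_i\qquad(g\in G_{K'}). \tag{3}$$

*Proof.* Let $\mathbf C$ be the completion of $\overline E$; we omit $\sigma$ from the notation. By Tate's theory (see [ST, §3]), the $\mathcal O_K$-module ${\rm Hom}_{\mathcal O_{\mathbf C}}(\mathfrak G,\widehat{\mathbb G}_m)$ has a generator
$$H(T)=\exp(\Omega\log_{\mathfrak G}T)\in1+T\mathcal O_{\mathbf C}[[T]].$$
The pairing $(\beta,x)\mapsto H([\beta x]\varpi_j)$ on $\mathcal O_K/\pi^j$ is perfect.

Put $\Delta=|\Omega\,\omega_{\rm id}\pi^{b-c}|$, and define $a$ by $p^4\le\Delta r_a<p^5$. Fix $j$ with $|\pi^{j-b}|\le|p^7\Omega|$, and put $m=c-j$. Choose $c_0$ so that $c\geq c_0$ forces $a\ge a_0$ and $m\ge j$.

Since $t_\pi=w_{\rm id}t$, these choices give $t_\pi/\pi^m\in p^2B_a^+$. The element
$$y_m-_{\mathfrak G}\exp_{\mathfrak G}(t_\pi/\pi^m)\in B_a^+$$
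is killed by $[\pi^m]$ and is sent to $\varpi_m$ by $\theta$. It therefore equals $\varpi_m$. Hence $K''=K'(\varpi_m)$ lies in $B_a$, and
$$y_j=\varpi_j+_{\mathfrak G}\exp_{\mathfrak G}(t_\pi/\pi^j). \tag{4}$$

Take $E\supset K''$. The ring $B_a\otimes_{K'}E$ is then a product of rings permuted transitively by $G_{K'}$. One of them is $R=B_a\otimes_{K''}E$, with stabilizer $G_{K''}$. So it suffices to find a unit of $R$ satisfying (3) on $G_{K''}$. We first find one in $R\widehat\otimes_E\mathbf C$.

As $m\ge j$, the map $x\mapsto\eta_i(1+\pi^mx)$ is a character of $\mathcal O_K/\pi^j$. Choose $\beta_i\in\mathcal O_K$ such that it is the inverse of $x\mapsto H([\beta_ix]\varpi_j)$. The hypothesis on the ratios says that $|\beta_i-\beta_{i'}|\ge|\pi^b|$.

Put $u_i'=H([\beta_i]y_c)$ and $\mu_i=\Omega\beta_i/\pi^c$. For $g\in G_{K''}$ write $\chi_\pi(g)=1+\pi^mx$. By (4),
$$g(u_i')/u_i'=H([\beta_ix]y_j)=\eta_i(\chi_\pi(g))^{-1}\exp\big((g-1)(\mu_it_\pi)\big).$$

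Choose $\Omega'\in E$ with $|\Omega'/\Omega-1|\le|p^\nu|$, and set $\lambda_i=\Omega'\omega_{\rm id}\beta_i/\pi^c$. These satisfy the stated inequalities. The element $p^{b+5}\lambda_it$ is integral, so by (2) the element $\lambda_it-\mu_it_\pi$ is divisible by $p^2$. Then
$$u=u_i'\exp(\lambda_it-\mu_it_\pi)$$
is a unit satisfying (3) on $G_{K''}$.

Finally, expand $u$ and $u^{-1}$ in a Banach basis of $\mathbf C$ over $E$. The components of $u$ lie in $R$ and satisfy (3), and those of $u^{-1}$ satisfy the inverse equation. Some product of a component of $u$ and a component of $u^{-1}$ is non-zero. It lies in $R^{G_{K''}}=E$, so that component of $u$ is a unit. ∎

### 3.3. Formal types.

Let $L\subset K$ have degree $d$ over $\mathbb Q_p$. Let $\mathcal K=K_1\times\dots\times K_q$ be an étale $L$-algebra of degree $n$ which is split by $K$, and let $\iota_1,\dots,\iota_n\colon\mathcal K\to K$ be the $L$-algebra homomorphisms. Each $\iota_i$ factors through a field $K_{\gamma(i)}$.

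For a character $\delta$ of $\mathcal K^\times$, or of $\mathcal O_{\mathcal K}^\times$, let $\delta_i$ be its composite with the norm from $K$ to $K_{\gamma(i)}$ defined by $\iota_i$. Put
$$\mathcal N(\delta)=\bigoplus_\gamma{\rm Ind}_{K_\gamma}^L\,\mathcal O(\delta|K_\gamma^\times).$$
Its restriction to $G_K$ is $\bigoplus_i\mathcal O(\delta_i)$.

**Definition 3.2.** A finite order character $\psi$ of $\mathcal O_{\mathcal K}^\times$ is *generic* if, for some $b$ and some $c\ge c_0(K,b)$, the conductors of all the $\psi_i/\psi_j$ with $i\ne j$ lie between $c-b$ and $c$.

Fix such a $\psi$. Extend each $\sigma\colon L\to E$ to $\overline{\mathbb Q}_p$, and apply Lemma 3.1 to $\eta_i=\psi_i/\psi_1$. We obtain a disc $U=U_a$ of radius $r=r_a$, and matrices $\Lambda_\sigma={\rm diag}(\lambda_{\sigma,i})$.

Let $\mathcal T$ be the rigid space of continuous characters $\delta\colon\mathcal K^\times\to A^\times$ such that
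$$\delta(u)=\psi(u)\exp\Big(\sum_{\jmath\colon\mathcal K\to E}s_\jmath\,\jmath(\log u)\Big)\qquad(u\in1+p^2\mathcal O_{\mathcal K})$$
with power-bounded *weights* $s_\jmath\in A$. It is smooth of dimension $nd+q$, and stable under twisting by algebraic and by unramified characters. Every $\jmath$ is uniquely of the form $\sigma\iota_i$. Write $s_{\sigma,i}=s_{\sigma\iota_i}$ and $S_\sigma={\rm diag}(s_{\sigma,i})$.

Since $K'\subset B_a$, the space $U\times{\rm Spa}\,A$ is a disjoint union indexed by the embeddings of $K'$ in $E$. The pieces $U_\sigma=U\times_{K',\sigma}{\rm Spa}\,A$ represent the $G_L$-orbits, and each has stabilizer $G_{K'}$. Thus a $G_L$-bundle on $U\times{\rm Spa}\,A$ is the same thing as a $G_{K'}$-bundle on each $U_\sigma$. Write $\epsilon$ for the finite order character $\psi_1\circ\chi_\pi$.

**Proposition 3.3.** *For $\delta\in\mathcal T(A)$, the bundle $\mathcal O(\delta_i)\otimes\epsilon^{-1}$ has a generator $e_i$ on $U_\sigma$, compatible with base change in $A$, such that*
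$$g(e_i)=\chi(g)^{s_{\sigma,i}}\exp\big((\chi(g)-1)\lambda_{\sigma,i}t\big)\,e_i\qquad(g\in G_{K'}). \tag{5}$$

*Proof.* By (B2), this bundle is the trivial one twisted by $(\delta_i/\psi_1)\circ\chi_\pi$. For $g\in G_{K'}$ we have
$$(\delta_i/\psi_i)(\chi_\pi(g))=\exp\Big(\sum_\tau s_{\sigma\tau\iota_i}\,\sigma\tau(\log\chi_\pi(g))\Big).$$
Put $l_\tau=\log(w_\tau/\omega_\tau)\in p^\nu B_a^+$. Then $(g-1)l_\tau=\tau(\log\chi_\pi(g))$ for $\tau\ne{\rm id}$, while $(g-1)l_{\rm id}=\log\chi_\pi(g)-\log\chi(g)$. So we may take
$$e_i=u_i\exp\Big(-\sum_\tau s_{\sigma\tau\iota_i}l_\tau\Big).\qquad∎$$

Over $E$, equation (5) determines $e_i$ up to a constant.

## 4. The bundles $D(\delta,\Theta)$.

### 4.1. The formal solution at infinity.

Call $\Theta\in M_n(A)$ *bounded* if every cyclic product $\Theta_{i_1i_2}\Theta_{i_2i_3}\cdots\Theta_{i_ki_1}$, with $k\geq1$ and distinct indices, is power-bounded. Integral matrices are bounded, and so are all triangular matrices with integral diagonal. The condition is invariant under conjugation by diagonal matrices.

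Let $\mathcal S$ be the space of pairs $(\delta,(\Theta_\sigma))$, where $\delta\in\mathcal T$ and $\Theta_\sigma$ is bounded with diagonal $S_\sigma$. It is open in $\mathcal T\times\mathbb A^{dn(n-1)}$, hence smooth of dimension $dn^2+q$.

We drop $\sigma$ when it is fixed, and write $\nabla_\Theta=t\frac d{dt}+\Lambda t+\Theta$.

**Lemma 4.1.** *a) There is a unique series $F=1+\sum_{k\ge1}F_kt^{-k}$ with $\nabla_\Theta\circ F=F\circ\nabla_S$. It converges for $|t|\ge r/p^2$, and $\det F=1$.*

*b) The operators $\exp(\log\chi(g)\nabla_\Theta)$ define a continuous action of $G_{K'}$ on $\mathcal O^n$ over the rigid disc $|t|\le r$, semilinear for $t\mapsto\chi(g)t$. For $\Theta=S$ this is the action (5). On the annulus $r/p^2\le|t|\le r$, the matrix $F$ intertwines the two actions.*

*Proof.* Let $A_0$ be a ring of definition of $A$ containing $\mathcal O_E$ and the cyclic products. Let $\mathfrak a$ be the set of matrices whose $(i,j)$ entry lies in the $A_0$-span of the products of entries of $\Theta$ along paths from $i$ to $j$, the empty path included.

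Then $\mathfrak a$ is a ring containing $\Theta$ and the diagonal matrices over $A_0$. Removing cycles from paths shows that it is a finitely generated $A_0$-module.

a) The equation for $F$ reads
$$[\Lambda,F_{k+1}]=kF_k-\Theta F_k+F_kS\qquad(k\ge0). \tag{6}$$
Its off-diagonal part determines the off-diagonal part of $F_{k+1}$. Its diagonal part says
$$k(F_k)_{ii}=\sum_{j\ne i}\Theta_{ij}(F_k)_{ji}.$$
So $F$ exists and is unique. If $\lambda\in E$ has $|\lambda|=\Delta$, induction gives $k!\,\lambda^kF_k\in\mathfrak a$. As $|k!|\ge p^{-k}$ and $\Delta|t|\ge p^2$, the series converges. Since ${\rm tr}\,\Theta={\rm tr}\,S$, its determinant is constant.

b) Use the Gauss norms defined by the lattice $\mathfrak aA_0^n$. On the disc and on the annulus, $\nabla_\Theta$ and $\nabla_S$ have norm at most $p^{b+5}$, while $|\log\chi(g)|\le p^{-b-7}$. So the exponentials converge. The Leibniz rule gives semilinearity, and the remaining assertions follow by exponentiating the corresponding identities for the connections. ∎

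### 4.2. Definition of the bundles.

The set $\{x\in U:|t(x)|<r/p^2\}$ is the image of the closed subset $\{|\xi|<|p^{a+2}|\}$ of $Y$, and it is closed in $X$. Let $W$ be its complement. Then $X=U\cup W$ is a Galois stable open covering, and $U\cap W$ is the annulus $r/p^2\le|t|\le r$.

**Definition 4.2.** Let $(\delta,\Theta)\in\mathcal S(A)$. On $W\times{\rm Spa}\,A$, take the bundle $\mathcal N(\delta)$. On $U_\sigma$, take $\mathcal O^n\otimes\epsilon$, with the action of Lemma 4.1 b) for $\Theta_\sigma$ pulled back by $t$. Over the annulus, identify $\mathcal N(\delta)$ with $\mathcal O^n\otimes\epsilon$ by the basis $(e_i)$, and glue by $F_\sigma$. The resulting $G_L$-bundle is $D(\delta,\Theta)$.

The gluing is equivariant by Proposition 3.3 and Lemma 4.1, and the construction commutes with base change. If all the $\Theta_\sigma$ are diagonal, then $D(\delta,\Theta)=\mathcal N(\delta)$.

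Up to the finite order twist $\epsilon$, the $\sigma$-part of the completed stalk at $\infty$ is obtained by extension of scalars from $A[[t]]^n$, with action $\exp(\log\chi(g)\nabla_\sigma)$. This proves Theorem 1.1 a).

### 4.3. Morphisms.

Let $A$ be a finite local $E$-algebra. Consider an equivariant map $f\colon\mathcal N(\delta)\to\mathcal N(\delta')$ with a pole allowed at $\infty$. We call it *monomial* if its matrix $f_\sigma$ in the bases $(e_i)$, $(e'_i)$ is diagonal, with entries of the form $a_it^{m_i}$, for every $\sigma$.

The off-diagonal components of such a map vanish near $\infty$, hence everywhere. So it is induced by maps $f_\gamma\colon\mathcal O(\delta|K_\gamma^\times)\to\mathcal O(\delta'|K_\gamma^\times)$. Over $E$, these are described by (B2).

**Theorem 4.3.** *Restriction to $W$ identifies ${\rm Hom}(D(\delta,\Theta),D(\delta',\Theta'))$ with the set of monomial maps $f$ such that*
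$$P_\sigma=F'_\sigma f_\sigma F_\sigma^{-1}\in M_n(A[t])\qquad\text{for all }\sigma .$$

*Proof.* Let $h$ be a morphism, and let $P\in M_n(B_a\otimes_{K'}A)$ be its matrix on $U_\sigma$. By Lemma 2.3, the expansion of $P$ at $\infty$ lies in $M_n(A[[t]])$ and satisfies $\nabla_{\Theta'}P=P\nabla_\Theta$. By Lemma 2.2, this series converges to $P$ for $|t|\le r/p$.

On the annulus $r/p^2\le|t|\le r/p$, the matrix of $h|_W$ is therefore the Laurent series $f_\sigma=F'^{-1}PF$. Its entries satisfy
$$\Big(t\frac d{dt}+(\lambda_i-\lambda_j)t+s_i'-s_j\Big)f_{ij}=0 .$$
Choose an algebra norm on $A$ for which the weights have norm at most $1$, and use the Gauss norm at $|t|=r/p$.

If $i\ne j$, the middle term multiplies the norm by at least $p^3$, and the other terms do not increase it. So $f_{ij}=0$.

If $i=j$, the coefficient of $t^m$ is killed by $m+s_i'-s_i$. This is a unit for all but at most one $m$. So $f_{ii}$ is a monomial.

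Hence $h|_W$ extends across the disc to a monomial map $f$. The series $P=F'f_\sigma F^{-1}$ has finitely many positive powers of $t$ and no negative ones, so it is a polynomial. It is determined by $f$, and therefore so is $h$.

Conversely, suppose $f$ is monomial and the $P_\sigma$ are polynomial. Then the $P_\sigma$ are horizontal, hence equivariant, and they glue with $f|_W$ to a morphism. ∎

This is Theorem 1.1 b).

### 4.4. Deformations.

The torus $\mathbb G_m^q$ acts on $\mathcal S$: an element $u=(u_\gamma)$ conjugates each $\Theta_\sigma$ by ${\rm diag}(u_{\gamma(i)})$.

**Theorem 4.4.** *Let $z=(\delta,\Theta)\in\mathcal S(E)$ and $D=D(z)$. The map $T_z\mathcal S\to{\rm Ext}^1(D,D)$ is surjective, and its kernel is the tangent space to the orbit of $z$.*

*Proof.* By (B2), a monomial endomorphism of $\mathcal N(\delta)$ is a constant $u\in E^q$. The matrix $FuF^{-1}=u+O(1/t)$ is polynomial exactly when it equals $u$, which happens exactly when $u$ commutes with $\Theta$. So ${\rm End}(D)$ is the Lie algebra of the stabilizer of $z$. Let $h^0$ be its dimension.

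We have $D(1)\cong D(\delta',\Theta')$, with $\delta'/\delta=\mathrm N|\mathrm N|$ for $\mathrm N$ the norm to $\mathbb Q_p$, and with $\Theta'$ diagonally conjugate to $\Theta+1$. The character $\mathrm N|\mathrm N|$ is not algebraic on any factor $K_\gamma^\times$. So ${\rm Hom}(D,D(1))=0$ by Theorem 4.3, and (B3) gives
$$\dim{\rm Ext}^1(D,D)=dn^2+h^0 .$$

Now let $(\delta',\Theta')\in\mathcal S(E[\varepsilon])$ be a tangent vector in the kernel. There is an isomorphism $D\otimes E[\varepsilon]\to D(\delta',\Theta')$ reducing to the identity. Its monomial map $f$ also reduces to the identity, so the entries of $f_\sigma$ are constant units.

Thus every $f_\gamma$ is an isomorphism on the whole curve. By (B2), $\delta'=\delta$ and $f$ is an element $u\in(1+\varepsilon E)^q$. The polynomial $P=u+O(1/t)$ equals $u$, and so $\Theta'=u\Theta u^{-1}$. Conversely, conjugation by $u$ does not change the bundle.

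The kernel therefore has dimension $q-h^0$, and the image has dimension $dn^2+h^0$. ∎

**Corollary 4.5.** *Let $\mathcal V$ be an affinoid family of representations of $G_L$ whose fibre $V$ at an $E$-point $v$ satisfies $V\otimes\mathcal O\cong D(z)$. Then, near $v$, the bundle $\mathcal V\otimes\mathcal O$ is the pull-back of $D$ by a morphism to $\mathcal S$ sending $v$ to $z$.*

*Proof.* Choose a basis of a stable lattice in $V$. Let $\mathfrak X^\square$ be the generic fibre of the framed deformation ring of its reduction. As $G_L$ is topologically finitely generated, every framed family through $V$ is locally induced by a map to $\mathfrak X^\square$.

By (B4), we obtain a map to $\mathfrak X^\square$ from a neighbourhood of $(z,1)$ in $\mathcal S\times{\rm GL}_n$. It is surjective on tangent spaces by Theorem 4.4. Restrict it to a smooth subspace on which the tangent map is bijective. The restriction is an isomorphism on completed local rings, hence a local isomorphism. Compose its inverse with the map classifying $\mathcal V$, and project to $\mathcal S$. ∎

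This proves Theorem 1.1 c).

## 5. The de Rham locus.

### 5.1. The case of arbitrary rank.

**Theorem 5.1.** *For $(\delta,\Theta)\in\mathcal S(E)$, the following are equivalent:*

*i) $D(\delta,\Theta)$ is de Rham;*

*ii) every $\nabla_\sigma$ has $n$ independent solutions in $E((t))^n$;*

*iii) all the $s_{\sigma,i}$ are integers, and all the $F_\sigma$ are polynomials in $1/t$.*

*In this case $D(\delta,\Theta)$ is potentially crystalline, and its Weil–Deligne representation is induced from the smooth character $\delta\kappa^{-s}$.*

*Proof.* Lemma 2.3, applied to the modules $t^{-N}E[[t]]^n$, shows that i) and ii) are equivalent.

If iii) holds, the columns of $Ft^{-S}e^{-\Lambda t}$ are solutions. Moreover the gluing map extends meromorphically to $U$. So $D(\delta,\Theta)$ is a modification of $\mathcal N(\delta)$, hence of $\mathcal N(\delta\kappa^{-s})$, and (B5) gives the last assertion.

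Assume ii), and fix $\sigma$ and $i$. Let $\mathfrak L$ be the $E[[t]]$-lattice spanned by the solutions. It is stable under
$$\partial=t^{-1}\nabla_\Theta-\lambda_i=\frac d{dt}+(\Lambda-\lambda_i)+\frac\Theta t .$$
Let $\mathfrak L_N$ be the finite dimensional space of Laurent polynomials of degree at most $N$ in $\mathfrak L$. The operator $\partial$ maps $\mathfrak L_N$ into the subspace where the $i$-th coordinate has no term $t^N$. For large $N$ this subspace is proper. So $\partial$ kills a non-zero Laurent polynomial $v$.

The vector $F^{-1}v\in E((1/t))^n$ is killed by $\nabla_S-\lambda_it$. Its coordinates other than the $i$-th vanish, as one sees from their terms of highest degree. The $i$-th coordinate is a non-zero multiple of $t^{-s_i}$. Hence $s_i\in\mathbb Z$, and the $i$-th column of $F$ is a multiple of $t^{s_i}v$. ∎

**Theorem 5.2.** *Let $\delta_0$ be a smooth character of $\mathcal K^\times$ extending $\psi$. Let $D$ be a de Rham bundle whose Weil–Deligne representation is induced from $\delta_0$. Then $D\cong D(\delta_0\kappa^m,\Theta)$ for some integers $m_{\sigma,i}$ and some upper triangular matrices $\Theta_\sigma$.*

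*Proof.* By (B5), $D$ is a modification of $\mathcal N(\delta_0)$. It is determined by one lattice for each $\sigma$, and this lattice comes from a filtration on the span of the invariant vectors $e^{-\lambda_it}e_i$. So it descends to an $E[[t]]$-lattice $\mathfrak L\subset E((t))^n$ which is stable under $t\frac d{dt}+\Lambda t$.

By column operations we can write
$$\mathfrak L={\rm diag}(t^{m_i})\,G\,E[[t]]^n,$$
where $G$ is upper unipotent with off-diagonal entries in $t^{-1}E[t^{-1}]$. In the basis $(t^{m_i}e_i)$ the connection is $\nabla_S$, with $S={\rm diag}(m_i)$. We have
$$G^{-1}\nabla_SG=t\frac d{dt}+\Lambda t+\Theta+O(1/t),$$
where $\Theta$ is upper triangular with diagonal $S$. This operator preserves $E[[t]]^n$, so the term $O(1/t)$ vanishes. Thus $\Theta$ is bounded, and $G^{-1}$ is its series $F$.

Up to constants, $(t^{m_i}e_i)$ is the basis of Proposition 3.3 for $\delta_0\kappa^m$. After conjugating $\Theta$ by these constants, $D$ and $D(\delta_0\kappa^m,\Theta)$ are modifications of $\mathcal N(\delta_0)$ with the same lattices. ∎

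The proof of Theorem 1.1 is complete.

### 5.2. The case $n=2$.

Fix $\sigma$ and write $\Theta=\begin{pmatrix}s_1&x\\y&s_2\end{pmatrix}$, with eigenvalues $h_1,h_2$. Then
$$s_1+s_2=h_1+h_2,\qquad xy=(s_1-h_1)(h_2-s_1). \tag{7}$$
Let $(a_k,b_k)$ be the first column of $F_k$. Equation (6) gives $b_1=y/(\lambda_1-\lambda_2)$ and, for $k\ge1$,
$$ka_k=xb_k,\qquad(\lambda_2-\lambda_1)\,k\,b_{k+1}=(k+s_1-h_1)(k+s_1-h_2)\,b_k . \tag{8}$$
The second column is obtained by exchanging $(s_1,\lambda_1,x)$ with $(s_2,\lambda_2,y)$.

**Corollary 5.3.** *Suppose $x\ne0$. Condition iii) of Theorem 5.1 holds at $\sigma$ if and only if $h_1,h_2,s_1$ are integers and*
$$\min(h_1,h_2)<s_1\le\max(h_1,h_2).$$

*Proof.* Both conditions imply $s_1,s_2\in\mathbb Z$, so assume this. The second column is polynomial exactly when some $h_i-s_2$ is a positive integer. By (7), this means that the $h_i$ are integers and $s_1>\min h_i$.

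Granting that, the first column is polynomial exactly when $s_1<\max h_i$ or $y=0$. By (7), the latter means $s_1=\max h_i$. ∎

**Remark 5.4.** Suppose $y=0$, and put $s=s_1-s_2$ and $\lambda=\lambda_1-\lambda_2$. The upper right entry of $F$ is
$$-\frac x\lambda\Big(1+\frac1\lambda\frac d{dt}\Big)^{s-1}\Big(\frac1t\Big).$$
This is a $p$-adic power of a connection, like the powers of the Gauss–Manin connection in [AI].

Take $\mathcal K=L\times L$, $\delta=(\delta',\delta'')$ and all $y_\sigma=0$. Then $(x_\sigma)\mapsto D(\delta,\Theta)$ is a linear map
$$E^d\longrightarrow{\rm Ext}^1(\mathcal O(\delta''),\mathcal O(\delta')).$$
It is injective, because the proof of Theorem 4.4 gives ${\rm End}(D)=E$ whenever some $x_\sigma\neq0$. By (B3) it is bijective.

When the weights are integers, the de Rham extensions are those with $x_\sigma=0$ for every $\sigma$ at which $s\le0$. So on a region of weights with fixed signs, the Bloch–Kato subspace is a fixed coordinate subspace. For $d=2$ this is the local Galois counterpart of the variation of the infinity type in [AI].

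## 6. Modular points in the deformation space.

Let $p$ be odd. We use two global theorems.

**(G1)** If $f$ has weight at least $2$ and no complex multiplication, then $H^1_f(\mathbb Q,{\rm ad}\,\rho_f)=0$ [NT]. The local components of $f$ are generic. Hence this group consists of all classes in $H^1(G_{\mathbb Q,\Sigma},{\rm ad}\,\rho_f)$ which are de Rham at $p$ [NT, §1].

**(G2)** An odd irreducible two-dimensional $p$-adic representation of $G_{\mathbb Q,\Sigma}$ which is de Rham at $p$ with distinct weights is a Tate twist of the representation of a newform. This is the work of Kisin, Emerton, Hu–Tan, Skinner–Wiles and Pan. See [Pa, Thm. 1.0.4], and [Zh] for the remaining case at $p=3$.

*Proof of Theorem 1.2.* We first check that $\rho_f|G_{\mathbb Q_p}$ has generic type. If $n_0\geq2$, then $f$ is not special at $p$. As $p$ is odd, its Weil–Deligne representation is induced from a character of $\mathcal K^\times$. Here either $\mathcal K=\mathbb Q_p^2$ and $K=\mathbb Q_p$, or $\mathcal K=K$ is one of the three quadratic extensions.

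Let $c$ be the conductor of $\psi_1/\psi_2$, and put $c'=\max(c,1)$. In the split case, some twist of $f$ has level exponent $c$ at $p$. In the quadratic case, $\psi$ is Galois invariant on $1+\pi^{c'}\mathcal O_K$. Since $K/\mathbb Q_p$ is tame, $\psi$ factors there through the norm, so some twist of $f$ has level exponent at most $2c'$. Thus for $n_0$ large we have $c\ge c_0(K,0)$ for each of the four fields $K$, and $\psi$ is generic.

By Theorem 5.2, $\rho_f|G_{\mathbb Q_p}$ is some $D(\delta,\Theta)$ with $y=0$ and $\{s_1,s_2\}=\{0,k-1\}$. If $x=0$, its restriction to $G_K$ would be a sum of two characters. So $x\ne0$, and Corollary 5.3 gives $s_1=k-1$ and $s_2=0$. The same hypothesis shows that $f$ has no complex multiplication.

Since $\rho_f$ is absolutely irreducible, a neighbourhood $\mathcal U$ of it in $\mathfrak X$ carries a family of representations, and the completed local ring at $\rho_f$ is its universal deformation ring [Ch, §4]. By Corollary 4.5, after shrinking $\mathcal U$, the restriction of this family to $G_{\mathbb Q_p}$ is $D(\delta,\Theta)$ with $\delta$ and $\Theta$ analytic on $\mathcal U$.

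Shrink $\mathcal U$ further so that all the $\rho_u$ are odd and irreducible, $x$ is a unit, and the eigenvalues $h_1,h_2$ of $\Theta$ are analytic and everywhere distinct. Label them so that $h_1=0$ at $\rho_f$. Put $s=s_1$.

We claim that $(h_1,h_2,s)$ is injective on the tangent space $H^1(G_{\mathbb Q,\Sigma},{\rm ad}\,\rho_f)$. Consider a deformation over $E[\varepsilon]$ on which these three functions are constant. By (7), $s_2=0$ and $y=0$. The recursion (8) holds over $E[\varepsilon]$. It shows that the first column of $F$ is constant and that the second terminates, because $h_2-s_2=k-1$ is a positive integer.

So the local deformation is a modification of $\mathcal N(\delta\kappa^{-(s_1,s_2)})$, whose character is smooth. It is therefore de Rham, and the global class vanishes by (G1). This proves the claim.

Hence $\dim H^1\le3$. As $\rho_f$ is odd, the global Euler characteristic formula gives $\dim H^1-\dim H^2=3$. So $H^2=0$, the space $\mathfrak X$ is smooth of dimension $3$ at $\rho_f$, and $(h_1,h_2,s)$ is a local isomorphism there. Replace $\mathcal U$ by a polydisc in these coordinates.

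Conditions ii) and iii) are equivalent by Theorem 5.1 and Corollary 5.3. Condition i) implies ii), and the converse is (G2). ∎

**Corollary 6.1.** *Keep the hypotheses of Theorem 1.2. For the primes $\ell\notin\Sigma$ there are power series $a_\ell(k',m)$ over a single finite extension $E$ of $\mathbb Q_p$, convergent for $|k'-k|,|m|\le p^{-M}$, with the following properties.*

*a) For all integers $k'\equiv k$ and $m\equiv0\pmod{p^M}$ with $0\le m\le k'-2$, the $a_\ell(k',m)$ are the Hecke eigenvalues of a newform $f_{k',m}$ of weight $k'$. One has $f_{k,0}=f$.*

*b) These forms are distinct, and every newform of weight at least $2$ whose representation lies in $\mathcal U$ is one of them. In particular, for $k'\ge2$ congruent to $k$ modulo $p^M$, the set $\mathcal U$ contains exactly $\lfloor(k'-2)/p^M\rfloor+1$ newforms of weight $k'$.*

*c) If $f$ is supercuspidal at $p$, so are all the $f_{k',m}$. Otherwise the Frobenius slopes of $f_{k',m}$ are $\alpha+m$ and $k'-1-\alpha-m$, for a constant $\alpha$.*

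*Proof.* Let $a_\ell(k',m)$ be the trace of Frobenius at $\ell$ at the point
$$(h_1,h_2,s)=(0,\;k'-1,\;k'-1-m).$$
Since $h_1\ne h_2$ on the whole polydisc, $p^M$ does not divide $k-1$. So $h_2$ never vanishes, and a newform in $\mathcal U$ must have $h_1=0$. Now a) and b) follow from Theorem 1.2.

By Theorem 5.1, the Weil–Deligne representation of $f_{k',m}$ is induced from a smooth character equal to $\psi$ on $1+p^2\mathcal O_{\mathcal K}$. The character $\psi_1/\psi_2$ is non-trivial on $1+p^2\mathcal O_K$, by the choice of $c_0$. So this representation is irreducible when $\mathcal K$ is a field.

In the split case the slopes of the form are $s_i-v_p(\delta_i(p))$. Here $s_2=m$, the two slopes add up to $k'-1$, and the unit $\delta_2(p)$ has constant valuation on the polydisc. ∎

## References.

[AI] F. Andreatta, A. Iovita: *Katz type $p$-adic $L$-functions for primes $p$ non-split in the CM field*, arXiv:1905.00792.

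[An] J. An: *Irreducible components of crystabelline deformation rings: the wildly ramified case*, arXiv:2610.16225.

[Ba] F. Baldassarri: *Differential modules and singular points of $p$-adic differential equations*, Adv. Math. **44** (1982).

[Be] L. Berger: *Construction de $(\varphi,\Gamma)$-modules: représentations $p$-adiques et $B$-paires*, Algebra Number Theory **2** (2008).

[Ch] G. Chenevier: *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, London Math. Soc. Lecture Note Ser. **414** (2014).

[Col] P. Colmez: *Espaces de Banach de dimension finie*, J. Inst. Math. Jussieu **1** (2002).

[Con] A. Conti: *$p$-adic rigidity of eigenforms of infinite slope*, arXiv:2403.16918.

[EGH] M. Emerton, T. Gee, E. Hellmann: *An introduction to the categorical $p$-adic Langlands program*, arXiv:2210.01404.

[FF] L. Fargues, J.-M. Fontaine: *Courbes et fibrés vectoriels en théorie de Hodge $p$-adique*, Astérisque **406** (2018).

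[Fo] J.-M. Fontaine: *Arithmétique des représentations galoisiennes $p$-adiques*, Astérisque **295** (2004).

[GM] F. Gouvêa, B. Mazur: *On the density of modular representations*, in "Computational perspectives on number theory", AMS/IP Stud. Adv. Math. **7** (1998).

[JM] M. Jimbo, T. Miwa: *Monodromy preserving deformation of linear ordinary differential equations with rational coefficients II*, Physica D **2** (1981).

[KL] K. Kedlaya, R. Liu: *On families of $(\varphi,\Gamma)$-modules*, Algebra Number Theory **4** (2010).

[KPX] K. Kedlaya, J. Pottharst, L. Xiao: *Cohomology of arithmetic families of $(\varphi,\Gamma)$-modules*, J. Amer. Math. Soc. **27** (2014).

[Li] R. Liu: *Cohomology and duality for $(\varphi,\Gamma)$-modules over the Robba ring*, Int. Math. Res. Not. (2008).

[LWX] R. Liu, D. Wan, L. Xiao: *The eigencurve over the boundary of weight space*, Duke Math. J. **166** (2017).

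[Mi] Y. Mikami: *Geometric properties of the analytic Emerton–Gee stack*, arXiv:2610.38115.

[NT] J. Newton, J. Thorne: *Adjoint Selmer groups of automorphic Galois representations of unitary type*, J. Eur. Math. Soc. **25** (2023).

[Pa] L. Pan: *The Fontaine–Mazur conjecture in the residually reducible case*, J. Amer. Math. Soc. **35** (2022).

[RJ] J. Rodrigues Jacinto: *$(\varphi,\Gamma)$-modules de de Rham et fonctions $L$ $p$-adiques*, Algebra Number Theory **12** (2018).

[ST] P. Schneider, J. Teitelbaum: *$p$-adic Fourier theory*, Doc. Math. **6** (2001).

[Zh] X. Zhang: *On the Fontaine–Mazur conjecture for $p=3$*, arXiv:2412.06812.
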